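# Asymptotic normality and efficiency of maximum likelihood for sparse networks with continuous latent variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Latent space models for networks are commonly fitted through a likelihood in which the latent positions are integrated out. The limit theory of this likelihood has been developed for blockmodels, where the latent variables can be recovered exactly. We prove local asymptotic normality, efficiency of maximum likelihood, and the Wilks and Bernstein–von Mises theorems for latent variables on a manifold, when the expected degree grows faster than $\log n$ and more slowly than $n$. The results cover the distance model of Hoff, Raftery and Handcock. In contrast to the blockmodel, information is lost by not observing the positions, and we determine the loss exactly.

## 1. Introduction

Many network models attach an unobserved variable to each vertex and let the edges be independent given these variables. In the stochastic blockmodel the variable is a class label. It is continuous in the distance model [Hoff, Raftery and Handcock (2002)], the latent position cluster model [Handcock, Raftery and Tantrum (2007)] and mixed membership models [Airoldi et al. (2008)]. Likelihood and Bayesian inference for all of these rest on an integral over $n$ latent variables that does not factor.

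For the blockmodel, Celisse, Daudin and Pierre (2012) obtained consistency results. Bickel, Choi, Chang and Zhang (2013) showed that when the degree grows faster than $\log n$, maximum likelihood behaves as if the labels were observed; see also Brault, Keribin and Mariadassou (2020). The argument depends on recovering every label without error, which is impossible for continuous variables.

Theory for continuous models has followed other routes. One treats the positions as parameters [Shalizi and Asta (2017), Li et al. (2023), Tian, Sun and He (2026)]. Another substitutes spectral estimates for the positions in a random dot product graph [Levin and Levina (2019)]. In this way Athreya et al. (2021) estimate a distribution on a known curve efficiently. Outside the network setting, Cui and Xu (2026) study marginal likelihood in high-dimensional latent variable models. To our knowledge, neither the Fisher information of the graph nor the limit law of the integrated likelihood estimate has been found for the distance model, or for any general class of continuous models.

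In this paper we find both. Parameters of the latent distribution are estimated at rate $\sqrt n$, as accurately as if the positions were known up to motions that preserve the edge probabilities. Parameters of the edge probabilities are estimated at rate $\sqrt{n\lambda}$, where $\lambda$ is the order of the degree. For these, the graph loses exactly the part of the score that can be imitated by moving the positions. The proof rests on an expansion of nonlinear statistics of the leading eigenvectors, which holds for kernels of infinite rank.

## 2. Preliminaries

### 2.1. Latent variable model

Let $\mathcal Z$ be a second countable Riemannian manifold without boundary. It need not be compact or connected, and its components may have different dimensions, including zero. Let $\pi_\alpha$ be probability densities on $\mathcal Z$, and let $S_\beta$ be positive symmetric functions on $\mathcal Z^2$. The parameter $\theta=(\alpha,\beta)$ ranges over a compact set $\Theta\subset\mathbb R^{d_1}\times\mathbb R^{d_2}$, and $d=d_1+d_2$.

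In the terminology of Bickel et al. (2013), the *complete graph model* (CGM) for the positions $Z$ and the adjacency matrix $A$ has density
$$
f(Z,A;\theta)=\prod_i\pi_\alpha(Z_i)\prod_{i<j}P_{ij}^{A_{ij}}(1-P_{ij})^{1-A_{ij}},\qquad P_{ij}=\rho S_\beta(Z_i,Z_j).
$$
We observe only $A$, which follows the *graph model* (GM) $g(A;\theta)=\int f(z,A;\theta)\,dz$.

The sequence $\rho=\rho_n$ fixes the scale, and an unknown overall edge density can be included in $\beta$. Put $\lambda=n\rho$ and $\tau=(n\lambda)^{-1/2}$. We assume throughout that
$$
\rho\to0,\qquad \lambda/\log n\to\infty .
$$
The results also hold for the logistic link $P_{ij}=\rho S_\beta/(1+\rho S_\beta)$ if $\lambda=o(n^{2/3})$; see the end of the Appendix.

The true value $\theta_0$ is interior to $\Theta$. We write $\pi=\pi_{\alpha_0}$ and $S=S_{\beta_0}$.

**Condition 1.** On a neighborhood of $\Theta$, $\pi_\alpha(x)$ is continuously differentiable in $\alpha$, and each moment of its score is bounded. The family is differentiable in quadratic mean at $\alpha_0$, with score $\ell$. The kernels $S_\beta$ are uniformly bounded, and $\partial_\beta\log S_\beta(x,y)$ is bounded and jointly continuous. Its value at $\beta_0$ is denoted by $\dot s$.

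Let $Wu(x)=\int S(x,y)u(y)\,\pi(dy)$. Let $\mu_1,\mu_2,\dots$ be the nonzero eigenvalues of $W$ on $L^2(\pi)$, in order of decreasing modulus, with orthonormal eigenfunctions $\varphi_a$. The identity $\varphi_a=W\varphi_a/\mu_a$ defines them as bounded functions on all of $\mathcal Z$.

**Condition 2.** The set $\mathcal Z_0=\{\pi>0\}$ is open, $\pi$ is smooth on it, and the following hold.

(a) The map $x\mapsto\sqrt{S(x,\cdot)}$ is $C^1$ from $\mathcal Z_0$ to $L^2(\pi)$. On each compact $K\subset\mathcal Z_0$, the function $\sqrt{S(\cdot,y)}$ is Lipschitz with constant $b_K(y)$, where $b_K\in L^2(\pi)$ is locally bounded.

(b) If $u$ is bounded and $C^j$ on $\mathcal Z_0$, $j\ge0$, then $Wu$ is $C^{j+2}$ on $\mathcal Z_0$.

(c) If $x\in\mathcal Z_0$, $x_m\in\mathcal Z$ and $\varphi_a(x_m)\to\varphi_a(x)$ for all $a$, then $x_m\to x$.

(d) Put $J_B(x)=\int_B S^{-1}\nabla_xS\,\nabla_xS^T\,\pi(dy)$ and $J=J_{\mathcal Z_0}$. There are a constant $C$ and an open set $B$, relatively compact in $\mathcal Z_0$, such that $0<J(x)\le CJ_B(x)$ as quadratic forms for all $x\in\mathcal Z_0$.

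Parts (a) and (b) permit the cusp of the Euclidean distance. Part (c) extends the requirement that a blockmodel have distinct rows. Part (d) says that the vertices in a fixed bounded region supply a fixed share of the information about any position.

#### Displacements of the positions

Let $\mathcal H$ be the Hilbert space of symmetric functions with inner product
$$
\langle s,s'\rangle_S=\tfrac12\iint S\,s\,s'\,d\pi\,d\pi .
$$
Moving every position along a vector field $v$ changes the kernel at the rate
$$
Dv(x,y)=v(x)\cdot\nabla_xS(x,y)+v(y)\cdot\nabla_yS(x,y).
$$
Let $\mathcal V$ be the closure in $\mathcal H$ of the functions $Dv/S$ with $v\in C_c^\infty(\mathcal Z_0)$, and let $\Pi_{\mathcal V}$ be the projection onto it. Define
$$
\tilde s=\dot s-\Pi_{\mathcal V}\dot s,\qquad I_1=\int\ell\ell^T d\pi,\qquad I_2=\langle\tilde s,\tilde s^T\rangle_S,\qquad I=\operatorname{diag}(I_1,I_2). \tag{1}
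$$

Some displacements leave the kernel unchanged. Let $\mathcal K$ be the space of locally square integrable fields on $\mathcal Z_0$ with $Dv=0$ almost everywhere. Let $\mathcal N$ consist of their scores, that is, of the $u\in L^2(\pi)$ for which some $v\in\mathcal K$ satisfies $\int uh\,d\pi=\int v\cdot\nabla h\,d\pi$ for all $h\in C_c^\infty(\mathcal Z_0)$.

#### Identifiability of the model

A *symmetry* is a diffeomorphism of $\mathcal Z$ that preserves $\mathcal Z_0$, every $\pi_\alpha$ and every $S_\beta$.

**Condition 3.**

(a) For $\theta\in\Theta\setminus\{\theta_0\}$, the graphon $(S_\beta,\pi_\alpha)$ has positive cut distance from $(S,\pi)$.

(b) Every $\pi$-preserving map $\sigma$ with $S(\sigma x,\sigma y)=S(x,y)$ almost everywhere agrees almost everywhere with a symmetry.

(c) The components of $\ell$ are orthogonal to $\mathcal N$, and $I$ is nonsingular.

Graphons at cut distance zero give the same law to the array $(S(Z_i,Z_j))_{i<j}$ [Lovász (2012)], so (a) is ordinary identifiability. Part (b) excludes a $\theta_0$ with more symmetry than the rest of the model. The orthogonality in (c) is a normalization. When $\mathcal K$ consists of rigid motions, it is obtained by applying to $\pi_\alpha$ a rigid motion that depends smoothly on $\alpha$. This does not change $g$.

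### 2.2. Maximum likelihood estimates and spectral statistics

Let $\hat\theta=(\hat\alpha,\hat\beta)$ be any maximizer of $g(A;\theta)$ over $\Theta$. We study it through simpler statistics, which are defined relative to $\theta_0$.

Take $k$ with $|\mu_k|>|\mu_{k+1}|$, where $\mu_{k+1}=0$ if $W$ has rank $k$. Put $\varphi=(\varphi_1,\dots,\varphi_k)$, a row vector, and $\Lambda_0=\operatorname{diag}(\mu_1,\dots,\mu_k)$. Let $H_k$ be the group of orthogonal matrices that commute with $\Lambda_0$ and preserve the law of $\varphi(Z_1)$ under $\pi$.

Let $F$ be a symmetric function on $\mathbb R^k\times\mathbb R^k$ and $G$ a function on $\mathbb R^k$. We call $(F,G)$ *admissible* if both functions are bounded with bounded derivatives of all orders, both are invariant under $H_k$, and
$$
\int S(x,y)\nabla_1F(\varphi(x),\varphi(y))\,\pi(dy)+\nabla G(\varphi(x))=0\qquad\text{for all }x\in\mathcal Z. \tag{2}
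$$
This is an orthogonality condition in the sense of Neyman. The *influence functions* of the pair are
$$
s(x,y)=F(\varphi(x),\varphi(y)),\qquad h(x)=G(\varphi(x))+\int S(x,y)s(x,y)\,\pi(dy).
$$
Put $M=A/\lambda$. For an $n\times k$ matrix $X$ with rows $X_i$, let
$$
\mathcal T(A,X)=\frac1{2n}\sum_{i,j}M_{ij}F(X_i,X_j)+\frac1n\sum_iG(X_i).
$$

We evaluate $\mathcal T$ at the leading eigenvectors of $M$, rotated to match moments. Let $\chi$ be a smooth cutoff equal to one on $[0,1+\sup|\varphi|]$. For a $k\times k$ matrix $\Lambda$, set
$$
\mathbf m(X,\Lambda)=\Big(\Lambda,\ \big(n^{-1}\textstyle\sum_i\chi(|X_i|)X_i^{\otimes j}\big)_{1\le j\le j_0}\Big),\qquad
\mathbf m_0=\Big(\Lambda_0,\ \big(\textstyle\int\varphi^{\otimes j}d\pi\big)_{1\le j\le j_0}\Big).
$$
The substitution $(X,\Lambda)\mapsto(XO,O^T\Lambda O)$ acts on $\mathbf m$ by an isometry. A decreasing sequence of compact Lie groups is eventually constant, so we can fix $j_0\ge2$ such that the stabilizer of $\mathbf m_0$ is $H_k$.

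Consider the matrices $X$ with $X^TX=n\,\mathrm{Id}$ whose columns span the eigenspace of the $k$ eigenvalues of $M$ largest in modulus. Choose one minimizing $|\mathbf m(X,X^TMX/n)-\mathbf m_0|$, breaking ties by a fixed rule. The *spectral statistic* of $(F,G)$ is $T(A)=\mathcal T(A,X)$.

## 3. Results

### 3.1. Local asymptotic normality under the CGM

For $h\in L^2(\pi)$ and $s\in\mathcal H$, put $\bar h=h-\int h\,d\pi$ and, under $\theta_0$,
$$
Y_n(h,s)=\frac1{\sqrt n}\sum_i\bar h(Z_i)+\tau\sum_{i<j}(A_{ij}-P_{ij})s(Z_i,Z_j),\qquad \sigma^2(h,s)=\|\bar h\|_{L^2(\pi)}^2+\|s\|_S^2 .
$$

**Lemma 1.** *Under $\theta_0$, $Y_n(h,s)$ has variance at most $\sigma^2(h,s)$ and converges to $N(0,\sigma^2(h,s))$. If $h$ and $s$ are bounded, let $L'$ be the likelihood ratio of the CGM with density $\pi(1+\bar h/\sqrt n)$ and kernel $S(1+\tau s)$. Then $L'$ is bounded in $L^2$, and*
$$
\log L'=Y_n(h,s)-\tfrac12\sigma^2(h,s)+o_P(1).
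$$

*Proof.* The two sums are uncorrelated and $n^2\rho\tau^2=1$, which gives the variance bound. It therefore suffices to prove convergence for bounded $h,s$. Apply Lindeberg's theorem to the second sum conditionally on $Z$, and the ordinary central limit theorem to the first. The second moment of $L'$ is at most $(1+C/n)^n(1+C\rho\tau^2)^{n^2}$. The expansion follows from Taylor's formula and the law of large numbers, using $\rho\to0$. ∎

For $t=(t_1,t_2)\in\mathbb R^d$, define $\Delta_n$ by $t\cdot\Delta_n=Y_n(t_1\cdot\ell,\,t_2\cdot\tilde s)$. Then $\Delta_n\to N(0,I)$.

### 3.2. Asymptotic normality of maximum likelihood under the GM

Let $\theta_n(t)=(\alpha_0+t_1/\sqrt n,\ \beta_0+\tau t_2)$ and $L_n(t)=g(A;\theta_n(t))/g(A;\theta_0)$. Our main result approximates the likelihood ratio over the whole parameter space.

**Theorem 1.** *Assume Conditions 1–3. Under $\theta_0$, the function*
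$$
t\mapsto L_n(t)\,1\{\theta_n(t)\in\Theta\}-\exp\big(t\cdot\Delta_n-\tfrac12t^TIt\big)
$$
*converges to zero in probability, both uniformly on $\mathbb R^d$ and in $L^1(\mathbb R^d)$.*

The proof is in the Appendix. It combines two observations.

1. A change of latent coordinates does not affect the law of $A$, but it subtracts $Dv/S$ from the edge score. So the graph carries information at most $I$. This is the least favorable direction argument of semiparametric theory [Bickel, Klaassen, Ritov and Wellner (1993)].
2. The remaining score can be approximated by functions of $A$, so nothing further is lost. The general principle goes back to Le Cam and Yang (1988). Our work lies in constructing these functions.

**Theorem 2.** *Under Conditions 1–3,*
$$
\hat t:=\big(\sqrt n(\hat\alpha-\alpha_0),\ \sqrt{n\lambda}\,(\hat\beta-\beta_0)\big)=I^{-1}\Delta_n+o_P(1)\ \to\ N(0,I^{-1}).
$$
*The GM is locally asymptotically normal with information $I$, and $\hat\theta$ is regular and efficient.*

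*Proof.* The Gaussian curve in Theorem 1 has a fixed shape, and its maximum, which is at least one, is attained at $I^{-1}\Delta_n$. Uniform convergence gives the expansion of $\hat t$. Taking logarithms gives local asymptotic normality, uniformly on compact sets. If $t_n\to t$, Le Cam's third lemma shows that
$$
\hat t-t_n\to N(0,I^{-1})\quad\text{under }\theta_n(t_n). \tag{3}
$$
Thus $\hat\theta$ is regular and attains the bound in Hájek's convolution theorem [van der Vaart (1998)]. ∎

### 3.3. Asymptotic normality of spectral statistics under the GM

The next two results supply the second observation above. Both are proved in the Appendix. Write $\eta=|\theta-\theta_0|$.

**Theorem 3.** *Assume Condition 1. Let $T$ be the spectral statistic of an admissible pair with influence functions $s,h$. For each $p\ge2$ there are $\eta_0,C>0$ such that, for large $n$ and under any $\theta$ with $\eta\le\eta_0$,*
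$$
T-\mathbb E_\theta T=\frac1n\sum_i\big(h(Z_i)-\mathbb E_\theta h(Z_i)\big)+\frac1{n\lambda}\sum_{i<j}(A_{ij}-P_{ij})s(Z_i,Z_j)+r_n, \tag{4}
$$
*where $\|r_n\|_{L^p}\le Cn^{-1/2}(\eta+\lambda^{-1}+n^{-1/2})$. Moreover,*
$$
\mathbb E_\theta T-\mathbb E_{\theta_0}T=\int h\,d(\pi_\alpha-\pi)+\frac12\iint(S_\beta-S)s\,d\pi\,d\pi+O(\eta^2+\eta\lambda^{-1/2}). \tag{5}
$$

At $\theta_0$ the remainder $r_n$ is $o(\tau)$. The theorem does not say that the bias caused by estimating the positions is negligible. It says that this bias is nearly deterministic and varies slowly with $\theta$, which is all that the likelihood theory requires.

**Lemma 2.** *Assume Conditions 1–3, and fix $t$ and $\delta>0$. There is an admissible pair with $\|h-t_1\cdot\ell\|_{L^2(\pi)}<\delta$. There is another with $h\equiv0$ and $\|s-t_2\cdot\tilde s\|_S<\delta$.*

### 3.4. The distance model and other submodels

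For a blockmodel, $\mathcal Z$ is finite and $\mathcal V=\mathcal N=\{0\}$. Then $I$ is the complete data information, in agreement with Bickel et al. (2013). That agreement does not extend to continuous positions.

**Theorem 4.** *Let $\mathcal Z=\mathbb R^\nu$, $\pi_\alpha=N(0,\alpha\,\mathrm{Id})$ and $S_\beta(x,y)=e^{\beta-|x-y|}$, with $\Theta\subset(0,\infty)\times\mathbb R$. Conditions 1–3 hold at every interior point of $\Theta$. We have $I_1=\nu/(2\alpha_0^2)$ and*
$$
I_2=\frac12\inf_{v\in C_c^\infty}\mathbb E\Big[S(Z_1,Z_2)\Big(1+\frac{(v(Z_1)-v(Z_2))\cdot(Z_1-Z_2)}{|Z_1-Z_2|}\Big)^2\Big].
$$
*This number is positive and strictly smaller than the complete data information $\frac12\mathbb ES(Z_1,Z_2)$.*

*Proof.* Conditions 1 and 2(a) follow from dominated convergence. For 2(b), split $u$ into a part supported near $x$ and a part vanishing near $x$. The second derivatives of $e^{-|x|}$ are finite measures, which handles the first part. All its derivatives are bounded away from the origin, which handles the second.

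In 2(c), convergence of the $\varphi_a(x_m)$ means weak convergence of $S(x_m,\cdot)$. These rows depend continuously and injectively on $x_m$, and tend to zero at infinity. Hence $x_m\to x$.

For 2(d), let $B$ be the unit ball. For $|x|\le2$ use continuity and positivity of $J_B$. For $|x|>2$, split the integral defining $J$ at $|y|=|x|/2$. The Gaussian tail then gives
$$
v^TJ(x)v\le Ce^{-|x|}|x|^{-2}\big((v\cdot x)^2+|v|^2\big)\le C'v^TJ_B(x)v .
$$

The law of $S(Z_1,Z_2)$ determines $\beta$, through its upper endpoint, and then $\alpha$. A map preserving almost all distances agrees almost everywhere with a rigid motion, which is orthogonal if it preserves $\pi$. This gives 3(a) and 3(b).

If $(v(x)-v(y))\cdot(x-y)=0$ almost everywhere, fixing $\nu+1$ generic values of $y$ shows that $v$ is affine, with skew linear part. So $\mathcal N$ is spanned by the coordinate functions, which are orthogonal to the even function $\ell$.

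If $I_2=0$, Lemma 3(iii) in the Appendix gives a field with $(v(x)-v(y))\cdot(x-y)/|x-y|=-1$ almost everywhere. On almost every line this fails for almost every triple of points, because the left side is additive along the line. Finally, the field $v(x)=-x$ satisfies $\int v^TJv\,d\pi<\infty$, so $Dv/S=|x-y|$ lies in $\mathcal V$ by (7) below. It is not orthogonal to $\dot s=1$. ∎

For two further models, the conditions reduce to identifiability of the latent family.

- *Latent position cluster model.* Here $\pi_\alpha$ is a nondegenerate Gaussian mixture. The proofs of Conditions 1 and 2 and of $I_2>0$ are unchanged.
- *Mixed membership.* Suppose the memberships are logistic-normal and the block matrix is positive definite with positive entries. Locally in the parameter, an affine change of coordinates gives $S_\beta=\beta+x\cdot y$ on a bounded domain, with $\pi_\alpha$ supported on a simplex whose vertices are part of $\alpha$. The scores have all moments and the eigenfunctions span the affine functions, so Conditions 1 and 2 hold. Also $I_2>0$, because a solution of $v(x)\cdot y+x\cdot v(y)=1$ would be affine, and the resulting polynomial identity fails at the origin.

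## 4. Some statistical applications

We assume Conditions 1–3 throughout this section.

#### Wilks statistic and confidence regions

Theorems 1 and 2 give
$$
2\log\frac{g(A;\hat\theta)}{g(A;\theta_0)}=\Delta_n^TI^{-1}\Delta_n+o_P(1)\to\chi^2_d .
$$
Inverting this test gives confidence regions without computing the projection in (1).

#### Posterior distributions

Take a prior on $\Theta$ with a continuous density that is positive at $\theta_0$. By the $L^1$ statement in Theorem 1, the total variation distance between the posterior law of $t$ and $N(\hat t,I^{-1})$ tends to zero in probability. The usual Bayesian credible intervals for components of $\theta$ therefore have asymptotically correct coverage.

#### Score tests

By Theorem 3 and Lemma 2, a vector of centered and scaled spectral statistics approximates $\Delta_n$ in $L^2$ to any prescribed accuracy. The resulting test of $\theta_0$ has local power arbitrarily close to that of the likelihood ratio test. Each statistic requires a fixed number of eigenvectors, an optimization of fixed dimension, and one pass through the edges. Its null mean can be simulated.

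#### Parametric bootstrap

By (3), the law of the normalized estimation error under $\theta_n(t)$ converges to $N(0,I^{-1})$ uniformly for $t$ in compact sets. Since $\hat t$ is tight, the law obtained by refitting graphs simulated from $\hat\theta$ converges in probability to the same limit.

## 5. Conclusions

We have studied sparse networks with latent variables on a manifold, at degrees growing faster than $\log n$, and have reached two conclusions.

1. Maximum likelihood, likelihood ratio tests, posterior distributions and the parametric bootstrap have their classical properties, although the positions cannot be recovered exactly.
2. The information in the graph is obtained from the complete data scores by removing the effect of displacing the positions.

#### Discussion

Several questions remain open.

1. Our proof does not cover dense graphs or degrees of order $\log n$ and below.
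2. Condition 1 excludes latent densities that vanish only polynomially at a moving boundary, such as Dirichlet memberships with an unknown block matrix. Other rates may occur there.
3. We give no algorithm for maximizing $g$, and no result on its variational approximation. The blockmodel argument for the latter requires a posterior concentrated on one labeling, and so does not apply.

## Appendix: Proof of Theorem 1

Parts 1 and 2 prove Lemma 2. Parts 3–5 prove Theorem 3. Parts 6 and 7 deduce Theorem 1. We write $a\lesssim b$ for $a\le Cb$, with $C$ independent of $n$ and $\theta$.

Besides classical inequalities, we use three published results.

**(F1)** [Lei and Rinaldo (2015), Theorem 5.2.] Suppose the edges are independent, $n\max P_{ij}\lesssim\lambda$ and $\lambda\ge\log n$. For each $r$ there is $C$ such that $\|A-\mathbb EA\|_{\rm op}\le C\sqrt\lambda$ with probability at least $1-n^{-r}$.

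**(F2)** [Boucheron et al. (2005), Theorem 2.] Let $R$ be a function of independent variables. Let $R_e'$ be obtained by resampling variable $e$, and put $V=\sum_e\mathbb E'(R-R_e')^2$, where $\mathbb E'$ averages over the resampling. Then $\|R-\mathbb ER\|_{L^p}\le C_p\|\sqrt V\|_{L^p}$ for $p\ge2$.

**(F3)** [Lovász (2012), Lemma 10.16.] The weighted graph sampled at $n$ points from a $[0,1]$-valued graphon is within cut distance $C/\sqrt{\log n}$ of it, with probability at least $1-e^{-n/(2\log n)}$. The constant is absolute.

### Part 1: Edge weights orthogonal to displacements

Put $D^*s(x)=\int\nabla_xS(x,y)s(x,y)\,\pi(dy)$. For compactly supported $s$,
$$
\langle Dv/S,s\rangle_S=\int v\cdot D^*s\,d\pi . \tag{6}
$$
We also have
$$
\|Dv/S\|_S^2\le2\int v^TJv\,d\pi . \tag{7}
$$
Smooth compactly supported fields are dense for the norm on the right. Hence $Dv/S\in\mathcal V$ whenever that integral is finite.

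Call $s$ *simple* if it is a finite sum of terms $a\otimes b+b\otimes a$ with $a,b\in C_c^\infty(\mathcal Z_0)$. Call $(s,h)$ *closed* if $s$ is simple, $h\in C_c^\infty(\mathcal Z_0)$ and $D^*s=\nabla h$.

**Lemma 3.**

*(i) The functions $h$ occurring in closed pairs are dense in $\mathcal N^\perp$.*

*(ii) The functions $s$ for which $(s,0)$ is closed are dense in $\mathcal V^\perp$.*

*(iii) Every element of $\mathcal V$ equals $Dv/S$ for a locally square integrable $v$.*

*Proof.* Let $U\supset B$ be open and relatively compact in $\mathcal Z_0$. Since $J_B>0$, there are finitely many $\psi_l\in C_c^\infty(B)$ such that the vectors $\nabla W\psi_l(x)$ span the tangent space at every $x\in\bar U$. So any field $w$ on $U$ can be written as $\sum_lw_l\nabla W\psi_l$, where $w_l(x)$ is linear in $w(x)$ with smooth bounded coefficients. Extend $w_l$ by zero and set
$$
\mathsf Lw=\sum_l(w_l\otimes\psi_l+\psi_l\otimes w_l),\qquad \mathsf Kw=\sum_l\psi_l\nabla Ww_l .
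$$
Then $D^*\mathsf L=1+\mathsf K$.

The operator $\mathsf K$ is Hilbert–Schmidt on $L^2(U)$, so $1+\mathsf K$ has closed range of finite codimension. The same is then true of $D^*$, acting from symmetric functions in $L^2(U^2)$ to $L^2(U)$. Its range is $\mathcal K_U^\perp$, where
$$
\mathcal K_U=\{v\in L^2(U):Dv=0\text{ on }U^2\}
$$
is finite dimensional. By the closed range theorem, the range of $D$ in $L^2(U^2)$ is $(\ker D^*)^\perp$.

If $(1+\mathsf K)w\in C_c^\infty(U)$, then $w$ is continuous and compactly supported in $U$, by Condition 2(a). By Condition 2(b), $\mathsf K$ gains one derivative, so $w$ is smooth.

Now suppose that $s\in L^2(U^2)$ is symmetric and $D^*s\in C_c^\infty(U)$. Choose simple $s_m\to s$, with factors supported in $U$, such that $D^*(s-s_m)$ lies in the range of $1+\mathsf K$. This is possible because it imposes only finitely many continuous linear constraints. Solve $(1+\mathsf K)w_m=D^*(s-s_m)$ with $w_m\to0$. Then $w_m$ is smooth. The functions $s_m+\mathsf Lw_m$ show that
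$$
s\text{ is an }L^2\text{ limit of simple functions with the same image under }D^*. \tag{8}
$$

Since $J_B>0$, an element of $\mathcal K_U$ is determined by its restriction to $B$. Along an exhaustion $U_m\uparrow\mathcal Z_0$, the restriction maps $\mathcal K_{U_{m+1}}\to\mathcal K_{U_m}$ are therefore injective, and eventually bijective. Thus $\mathcal K$ is finite dimensional, and for large $m$ every element of $\mathcal K_{U_m}$ extends to an element of $\mathcal K$.

Let $h\in C_c^\infty$ satisfy $\int v\cdot\nabla h\,d\pi=0$ for all $v\in\mathcal K$. Then $\nabla h\in\mathcal K_{U_m}^\perp$ for large $m$, and (8) shows that $h$ belongs to a closed pair. The converse follows from (6). A linear functional vanishing on all such $h$ is a combination of the finitely many functionals that define them. Their orthogonal complement is therefore $\mathcal N$, which proves (i).

By (6), $\mathcal V$ is orthogonal to every $s$ for which $(s,0)$ is closed. Conversely, let $u\in\mathcal H$ be orthogonal to all such $s$. By (8), $Su$ is orthogonal to $\ker D^*$ in $L^2(U_m^2)$, so $Su=Dv_m$ there. After correcting by elements of $\mathcal K$, the $v_m$ are consistent. They define a locally square integrable $v$ with $Su=Dv$.

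On $\mathcal Z_0\times B$, both $u\sqrt S$ and $v(y)\cdot\nabla_yS/\sqrt S$ are square integrable, the latter because $J$ is bounded on $B$. Hence $\int v^TJ_Bv\,d\pi<\infty$. Condition 2(d) and (7) give $u\in\mathcal V$. This proves (ii) and (iii). ∎

### Part 2: Passing to eigenfunction coordinates

Let $(s,h)$ be closed, with $s=\sum(a\otimes b+b\otimes a)$. Put $c=h-\sum(aWb+bWa)$, which is smooth with compact support. The equation $D^*s=\nabla h$ becomes
$$
\nabla c+\sum(Wb\,\nabla a+Wa\,\nabla b)=0 . \tag{9}
$$
Let $K$ be a compact set containing all the supports, and let $K'\subset\mathcal Z_0$ be a compact neighborhood of $K$.

The eigenfunctions are smooth on $\mathcal Z_0$ by Conditions 2(a) and 2(b). For $x\in\mathcal Z_0$, the row $S(x,\cdot)$ and its derivatives lie in their closed span. Since $J>0$, the map $\varphi$ is an immersion on $K'$ for large $k$. For large $k$ it is also injective on $K'$, and $\varphi(K)$ has positive distance from $\varphi(\mathcal Z\setminus\operatorname{int}K')$. Indeed, an immersion separates sufficiently close points of $K'$, and any other failure as $k\to\infty$ would give a subsequence contradicting Condition 2(c).

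Let $\Psi$ be a smooth left inverse of $\varphi$ on a tubular neighborhood of $\varphi(\operatorname{int}K')$. Let $\chi_1$ be a cutoff, compactly supported in that neighborhood, equal to one near $\varphi(K)$ and zero near $\varphi(\mathcal Z\setminus\operatorname{int}K')$. For $u$ supported in $K$, put $u^e=\chi_1\cdot(u\circ\Psi)$.

Then $u^e\circ\varphi=u$ on $\mathcal Z$. Also $\nabla u^e(\varphi(x))$ is obtained from $\nabla u(x)$ by a linear map that does not depend on $u$. By (9), the functions
$$
F=\sum(a^e\otimes b^e+b^e\otimes a^e),\qquad G=c^e
$$
satisfy (2) and have influence functions $s,h$.

It remains to obtain invariance. For larger indices $k'$ at spectral gaps, the elements of $H_{k'}$ are block diagonal. Their restrictions to the first $k$ coordinates form a decreasing sequence of compact Lie groups, which equals some $\bar H$ for all large $k'$.

By compactness, any $O\in\bar H$ extends to a block orthogonal transformation of the whole sequence $(\varphi_a)$ that preserves its law and commutes with $W$. The sequence separates points of $\mathcal Z_0$, so this transformation is induced almost everywhere by a $\pi$-preserving map $\sigma$. That map preserves $S=\sum\mu_a\varphi_a\otimes\varphi_a$. By Condition 3(b) we may take $\sigma$ to be a symmetry. The identity $\varphi=(W\varphi)\Lambda_0^{-1}$ then gives $\varphi(\sigma x)=\varphi(x)O$ for every $x\in\mathcal Z$.

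Consequently $F(\cdot\,O,\cdot\,O)$ and $G(\cdot\,O)$ satisfy (2), with influence functions $s\circ\sigma$ and $h\circ\sigma$. Average them over $\bar H$ and regard the averages as functions of $k'$ coordinates. The resulting pair is admissible.

Symmetries preserve $\ell$, $\dot s$ and $\mathcal V$, and hence $\tilde s$. So averaging does not increase the distance from $h$ to $t_1\cdot\ell$, or from $s$ to $t_2\cdot\tilde s$. It also preserves the property $h\equiv0$. Lemma 2 now follows from Lemma 3 and Condition 3(c). ∎

### Part 3: An equation for the aligned eigenvectors

Fix an admissible pair and $p\ge2$, and work under $\theta$. For $n\times k$ matrices use $\langle X,X'\rangle=n^{-1}\operatorname{tr}X^TX'$. For $u=(X,\Lambda)$ put $\|u\|^2=\|X\|^2+|\Lambda|^2$. Let $X^*$ have rows $\varphi(Z_i)$, and define
$$
u^*=(X^*,\Lambda_0),\qquad \bar M=\big(S(Z_i,Z_j)/n\big),\qquad \bar M'=\bar M-X^*\Lambda_0X^{*T}/n .
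$$
Our aim is to control
$$
R=T-\mathcal T(A,X^*).
$$
Since $|R|\lesssim n$ always, events of probability $O(n^{-10p})$ are negligible in all the bounds below.

Let $q$ run over the bounded kernels $S(x,y)\varphi(y)$, $S(x,y)\nabla_1F(\varphi(x),\varphi(y))$ and $\varphi(y)^{\otimes j}$, $j\le j_0$. Put
$$
\zeta_i=\max_q\Big|\frac1n\sum_jq(Z_i,Z_j)-\int q(Z_i,y)\,\pi(dy)\Big|,\qquad
\zeta=\eta+n^{-1/2}+\zeta_1+\Big(\frac1n\sum_i\zeta_i^2\Big)^{1/2},
$$
and set $\varepsilon=\zeta+\lambda^{-1/2}$ and $\kappa=\zeta+\lambda^{-1}$. The total variation distance between $\pi_\alpha$ and $\pi$ is $O(\eta)$, so Hoeffding's inequality gives
$$
\|\zeta\|_{L^p}\lesssim\eta+n^{-1/2}. \tag{10}
$$

Fix $\mu'$ strictly between $|\mu_{k+1}|$ and $|\mu_k|$. Call $Z$ *regular* if $\|\bar M'\|_{\rm op}\le\mu'$ and $\zeta\le\zeta_*$, where $\zeta_*$ is a sufficiently small constant.

For small $\eta_0$, irregular $Z$ are negligible. For $\zeta$ this again follows from Hoeffding's inequality. For $\bar M'$, choose $j$ with $\sum_{a>k}\mu_a^{2j}<(\mu')^{2j}$. The trace of $(\bar M')^{2j}$ has mean $\sum_{a>k}\mu_a^{2j}+O(\eta+1/n)$, and it changes by $O(1/n)$ when one $Z_i$ changes. The bounded differences inequality applies.

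We now condition on a regular $Z$, so that $\varepsilon^2\lesssim\kappa$. Call a graph *typical* if
$$
\|M-\bar M\|_{\rm op}\le C_1\varepsilon,\qquad \max_i\sum_jM_{ij}\le C_1 .
$$
By (F1) and Chernoff's bound, we can choose $C_1$ so that, outside a negligible event, $A$ is typical, and so is every graph obtained from it by flipping one pair or isolating one vertex. For the last claim, note that a row of $M$ has Euclidean norm $O(\lambda^{-1/2})$.

Let $\Pi_1$ be the projection onto the tangent space at $\mathbf m_0$ of its orbit under $O(k)$. Let $\Pi_2$ be the projection onto the Lie algebra of $H_k$. Define
$$
N(u)=\big(X^TX/n-\mathrm{Id},\ \ \Pi_1(\mathbf m(u)-\mathbf m_0),\ \ \Pi_2(X^{*T}X/n)\big),
$$
$$
\mathcal E_M(u)=\big(MX-X\Lambda,\ N(u)\big).
$$
The three parts of $N$ have $k^2$ components in total, so there are as many equations as unknowns. The derivative $\partial\mathcal E_M$ is Lipschitz in $u$, uniformly in $n$. Write $\mathsf E=\partial\mathcal E_{\bar M}(u^*)$.

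**Lemma 4.** *The inverse of $\mathsf E$ is uniformly bounded. There is a ball of fixed radius about $u^*$ on which, for every typical graph, $\mathcal E_M$ is uniformly bi-Lipschitz and has a unique zero $\hat u=(\hat X,\hat\Lambda)$. This zero satisfies $\|\hat u-u^*\|\lesssim\varepsilon$ and $T(A)=\mathcal T(A,\hat X)$.*

*Proof.* Write an increment of $u$ as $(X^*\Omega+X',\Gamma)$, with $X^{*T}X'=0$. We have $X^{*T}X^*/n=\mathrm{Id}+O(\zeta)$ and $\|\bar M'X^*\|\lesssim\zeta$. Up to an operator error $O(\zeta)$, the first component of $\mathsf E$ is therefore the orthogonal sum of
$$
X^*(\Lambda_0\Omega-\Omega\Lambda_0-\Gamma)\qquad\text{and}\qquad\bar M'X'-X'\Lambda_0 .
$$
The second term has norm at least $(|\mu_k|-\mu')\|X'\|$.

It remains to check that the population version of $\partial N$ is injective on increments with $X'=0$ and $\Gamma=\Lambda_0\Omega-\Omega\Lambda_0$. If its first part vanishes, $\Omega$ is skew, and the increment is an infinitesimal rotation. If the second part also vanishes, $\Omega$ lies in the Lie algebra of $H_k$. The third part then forces $\Omega=0$. This bounds $\mathsf E^{-1}$.

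For a typical graph, $\|\mathcal E_M(u^*)\|\lesssim\varepsilon$ and $\|\partial\mathcal E_M(u)-\mathsf E\|\lesssim\varepsilon+\|u-u^*\|$. So $u\mapsto u-\mathsf E^{-1}\mathcal E_M(u)$ is a contraction of a small fixed ball. This gives all the claims except the formula for $T$.

By Weyl's inequality, $M$ has at most $k$ eigenvalues of modulus above $\mu'+C_1\varepsilon$. Hence $\hat X$ spans its leading eigenspace. The vector $\mathbf m(\hat u)-\mathbf m_0$ is small and normal to the orbit of $\mathbf m_0$, so $\mathbf m_0$ is the unique nearest point of that orbit to $\mathbf m(\hat u)$. The minimizers in the definition of $T$ are thus the matrices $\hat XO$ with $O\in H_k$. By invariance they all give the same value of $\mathcal T$. ∎

We record two consequences of Taylor's formula for typical graphs. The gradient of $\mathcal T(A,\cdot)$ has rows
$$
\gamma_i(X)=\sum_jM_{ij}\nabla_1F(X_i,X_j)+\nabla G(X_i).
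$$
It is bounded and Lipschitz in $\|\cdot\|$, because the row sums of $M$ are bounded. By (2), $\gamma_i(X^*)$ has conditional mean $O(\zeta_i+\eta+1/n)$. By Rosenthal's inequality its fluctuation is $O(\lambda^{-1/2})$ in $L^p$. Thus, on the typical event,
$$
\|\gamma(\hat X)\|+|\gamma_1(X^*)|=O(\varepsilon)\quad\text{in conditional }L^p . \tag{11}
$$

Next, for any $n\times k$ matrix $\gamma$, let $(w,\omega)$ solve the adjoint equation $\partial\mathcal E_M(\hat u)^*(w,\omega)=(\gamma,0)$. Then $\|(w,\omega)\|\lesssim\|\gamma\|$, and for $u=(X,\Lambda)$ in the ball,
$$
\langle\gamma,X-\hat X\rangle=\langle(w,\omega),\mathcal E_M(u)\rangle+O\big(\|\gamma\|\,\|u-\hat u\|^2\big). \tag{12}
$$

Finally we bound $b=\max_i|\hat X_i|$, using the leave-one-out method as in Abbe et al. (2020). Let $M^{(i)}$ and $X^{(i)}$ correspond to the graph with vertex $i$ isolated. By Lemma 4,
$$
\sqrt n\,\|\hat X-X^{(i)}\|\lesssim\sqrt n\,\|(M-M^{(i)})\hat X\|\lesssim|\hat X_i| .
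$$
So the rows of $X^{(i)}$ are $O(b)$. Given $Z$, this matrix is independent of row $i$ of $M$. Outside a negligible event, Bernstein's inequality gives, for all $i$,
$$
\Big|\sum_jM_{ij}X_j^{(i)}\Big|\lesssim1+\frac{\log n}\lambda\,b .
$$
Since $\hat X_i\hat\Lambda=\sum_jM_{ij}\hat X_j$, it follows that $b\lesssim1+(\lambda^{-1}\log n+\lambda^{-1/2})b$. Hence $b\lesssim1$.

Let $\mathcal G$ be the event on which this bound and all the typicality statements above hold.

### Part 4: Changing one edge

On $\mathcal G$, flip the pair $\{i,j\}$, and mark the new quantities by primes. Lemma 4 gives
$$
\|\hat u'-\hat u\|\lesssim\|(M'-M)\hat X\|\lesssim\frac1{\lambda\sqrt n}.
$$
In particular, each row of $\hat X$ changes by $O(1/\lambda)$. We have
$$
R'-R=\pm\frac{F(\hat X_i',\hat X_j')-F(X_i^*,X_j^*)}{n\lambda}+\mathcal T(A,\hat X')-\mathcal T(A,\hat X).
$$
Apply (12) with $\gamma=\gamma(\hat X)$, noting that $\mathcal E_M(\hat u')=((M-M')\hat X',0)$. This gives
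$$
n\lambda|R'-R|\lesssim|\hat X_i-X_i^*|+|\hat X_j-X_j^*|+|w_i|+|w_j|+\lambda^{-1},
$$
where $w$ does not depend on the pair.

Resampling $A_{ij}$ flips it with probability at most $A_{ij}+P_{ij}$, and these numbers have row sums $O(\lambda)$. The quantity $V$ in (F2) therefore satisfies
$$
V\lesssim\tau^2\big(\varepsilon^2+\|\gamma(\hat X)\|^2\big).
$$
Put $\bar R=\mathbb E_\theta[R\mid Z]$. Using (F2) and (11), and then averaging over $Z$ with (10), we obtain
$$
\|R-\bar R\|_{L^p}\lesssim\tau(\eta+\lambda^{-1/2}). \tag{13}
$$

### Part 5: Changing one vertex

Condition again on a regular $Z$. Let $A^\circ$ be the graph with vertex 1 isolated, with associated $M^\circ$ and zero $u^\circ=(X^\circ,\Lambda^\circ)$. Note that $X_1^\circ=0$. For any $X$, let $X_-$ be $X$ with its first row replaced by zero. The variable
$$
R^\circ=T(A^\circ)-\mathcal T(A^\circ,X_-^*)
$$
depends neither on $Z_1$ nor on the edges at vertex 1. We shall prove that
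$$
\mathbb E_\theta\big[\,|R-R^\circ|\ \big|\ Z\big]\lesssim\kappa/n . \tag{14}
$$

Write $O_1$ and $O_2$ for bounds in conditional $L^1$ and $L^2$ on $\mathcal G$. Functions of $A^\circ$ are bounded on the larger event that $A^\circ$ is typical, which preserves their independence from $m_j:=M_{1j}$. If $y=(y_j)$ is a function of $A^\circ$, this independence gives
$$
\mathbb E\Big[\Big|\sum_jm_jy_j-\frac1n\sum_{j\ne1}S_\beta(Z_1,Z_j)y_j\Big|^2\ \Big|\ Z,A^\circ\Big]\lesssim\frac{\|y\|^2}\lambda . \tag{15}
$$

*Averages are more accurate than single rows.* Consider a statistic
$$
\Phi(X)=\frac1n\sum_{i,j}M^\circ_{ij}\,\phi_{ij}(X_i,X_j)+\frac1n\sum_i\phi_i(X_i),
$$
where the functions $\phi_{ij},\phi_i$ are determined by $Z$ and are uniformly bounded in $C^2$. We claim that
$$
\Phi(X^\circ)=\mathbb E[\Phi(X^*)\mid Z]+O_1(\kappa). \tag{16}
$$
The standard deviation of $\Phi(X^*)$ is $O(\tau)$. The Taylor remainder about $X^*$ is $O(\varepsilon^2)$. The gradient at $X^*$ is within $O_2(\lambda^{-1/2})$ of its mean $y$, which has bounded norm. So it suffices to bound $\langle y,X^\circ-X^*\rangle$.

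Expanding the equation $\mathcal E_{M^\circ}(u^\circ)=0$ gives
$$
u^\circ-u^*=-\mathsf E^{-1}\mathcal E_{M^\circ}(u^*)+O(\varepsilon^2).
$$
The operator $\mathsf E$ is determined by $Z$. A fixed bounded linear functional of $\mathcal E_{M^\circ}(u^*)$ is affine in the edges, with mean $O(\zeta)$ and standard deviation $O(\tau)$. This proves (16).

Now put $\Xi(x;X)=\sum_jm_jF(x,X_j)+G(x)$. On $\mathcal G$,
$$
n(R-R^\circ)=\big[\Xi(\hat X_1;\hat X)-\Xi(X_1^*;X^*)\big]+n\big[\mathcal T(A^\circ,\hat X_-)-\mathcal T(A^\circ,X^\circ)\big]. \tag{17}
$$
Let $u_-=(\hat X_-,\hat\Lambda)$. The first component of $\mathcal E_{M^\circ}(u_-)$ has rows $-m_j\hat X_1$, and the second is $O(1/n)$. Lemma 4 and the Cauchy–Schwarz inequality give
$$
\|u_--u^\circ\|\lesssim\tau,\qquad\sum_jm_j|\hat X_j-X_j^\circ|\lesssim\lambda^{-1}. \tag{18}
$$

*The first bracket in (17).* By (15) and (18), $\sum_jm_j|\hat X_j-X_j^*|=O_2(\varepsilon)$. Also
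$$
\hat X_1\hat\Lambda=\sum_jm_j\hat X_j,\qquad \sum_jm_jX_j^*=X_1^*\Lambda_0+O_2(\varepsilon).
$$
Hence $\hat X_1-X_1^*=O_2(\varepsilon)$. By (11), the gradient of $\Xi(\cdot;\hat X)$ at $X_1^*$ is $O_2(\varepsilon)$ as well. Therefore
$$
\Xi(\hat X_1;\hat X)-\Xi(X_1^*;\hat X)=O_1(\varepsilon^2).
$$
By (18), replacing $\hat X$ with $X^\circ$ in $\Xi(X_1^*;\hat X)$ costs $O(1/\lambda)$. What remains is $\sum_jm_jy_j$, where
$$
y_j=F(X_1^*,X_j^\circ)-F(X_1^*,X_j^*),\qquad\|y\|\lesssim\varepsilon .
$$
This sum is $O_1(\kappa)$, by (15) followed by (16).

*The second bracket in (17).* Let $\gamma^\circ$ be the gradient of $\mathcal T(A^\circ,\cdot)$ at $X^\circ$, with its first row set to zero. That row plays no part, since both matrices in the bracket have first row zero. As in (11), $\|\gamma^\circ\|=O_2(\varepsilon)$.

Let $(w,\omega)$ be the adjoint solution in (12) for $A^\circ$ and $\gamma^\circ$. By (12) and (18), the second term of (17) is at most a constant times
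$$
\Big|\sum_jm_jw_j\Big|+|\omega|+\lambda^{-1}.
$$
Since $w$ is a function of $A^\circ$, (15) reduces the problem to showing that $\langle(w,\omega),y\rangle=O_1(\kappa)$ whenever $y=(y',y'')$ is determined by $Z$ and has bounded entries.

Put $(Y,\Gamma)=\mathsf E^{-1}y$. Since $\partial\mathcal E_{M^\circ}(u^\circ)=\mathsf E+O(\varepsilon)$,
$$
\langle(w,\omega),y\rangle=\langle\gamma^\circ,Y\rangle+O_1(\varepsilon^2).
$$
The identity $Y\Lambda_0=\bar MY-X^*\Gamma-y'$ shows that $Y$ has bounded entries, because the entries of $\bar M$ are $O(1/n)$. So $\langle\gamma^\circ,Y\rangle$ has the form $\Phi(X^\circ)$. By (2), $\mathbb E[\Phi(X^*)\mid Z]=O(\zeta)$. Now (16) applies, and (14) is proved.

*Completion of the proof of Theorem 3.* The argument for (14) applies to every vertex. Subtracting a function that does not depend on $Z_i$ leaves the $i$th Doob martingale difference of $\bar R$ unchanged. By (10) and (14), each difference has $L^p$ norm $O(n^{-1}(\eta+\lambda^{-1}+n^{-1/2}))$. Burkholder's inequality gives
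$$
\|\bar R-\mathbb E_\theta R\|_{L^p}\lesssim n^{-1/2}(\eta+\lambda^{-1}+n^{-1/2}). \tag{19}
$$

The statistic $\mathcal T(A,X^*)$ is the edge sum in (4) plus a bounded $U$-statistic in $Z$. The linear part of the latter has influence function $h+O(\eta+1/n)$, up to centering, and its degenerate part is $O(1/n)$ in $L^p$. With (13) and (19), this proves (4).

The CGM score for $\beta$ has mean zero given $Z$, and $L^2$ norm $O(1/\tau)$. The score for $\alpha$ is a centered function of $Z$ with $L^2$ norm $O(\sqrt n)$. Integrate their covariances with $R$ along the segment from $\theta_0$ to $\theta$. By (13) and (19),
$$
|\mathbb E_\theta R-\mathbb E_{\theta_0}R|\lesssim\eta(\eta+\lambda^{-1/2}).
$$
Finally,
$$
\mathbb E_\theta\mathcal T(A,X^*)=\frac{n-1}{2n}\iint S_\beta s\,d\pi_\alpha\,d\pi_\alpha+\int G\circ\varphi\,d\pi_\alpha .
$$
Expanding in $S_\beta-S$ and $\pi_\alpha-\pi$ gives (5). ∎

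### Part 6: The likelihood ratio at a fixed local parameter

Fix $t$ and $\delta>0$, and write $\theta_n(t)=(\alpha_n,\beta_n)$. Choose $v\in C_c^\infty(\mathcal Z_0)$ with
$$
\|t_2\cdot\dot s-Dv/S-t_2\cdot\tilde s\|_S<\delta .
$$
Let $\Upsilon$ be the flow of $v$ at time $-\tau$. Generate $(Z,A)$ under $\theta_n(t)$, and let $Q_n$ be the law of $((\Upsilon^{-1}Z_i)_i,A)$. This is a CGM with kernel $S_{\beta_n}(\Upsilon x,\Upsilon y)$, and its graph marginal is $g(\cdot;\theta_n(t))$.

The flow acts on square roots of densities by isometries that converge strongly to the identity. It moves $\sqrt\pi$ by $O(\tau)=o(n^{-1/2})$. The square root of the latent density under $Q_n$ is therefore
$$
\sqrt\pi\,\big(1+t_1\cdot\ell/(2\sqrt n)\big)+o(n^{-1/2})\quad\text{in }L^2 .
$$
By Conditions 1 and 2(a), Rademacher's theorem and dominated convergence, the square root of its kernel is
$$
\sqrt S\,\big(1+\tfrac\tau2(t_2\cdot\dot s-Dv/S)\big)+o(\tau)\quad\text{in }L^2(\pi\otimes\pi).
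$$

Take $h$ from the first pair in Lemma 2 and $s$ from the second. Let $Q_n'$ be the perturbed CGM of Lemma 1, with likelihood ratio $L'$. Apply subadditivity of squared Hellinger distance, first to the $n$ positions and then, conditionally on them, to the edges. Since $n^2\rho\tau^2=1$, we get $\|Q_n-Q_n'\|_{\rm TV}\le C\delta+o(1)$, with $C$ independent of $\delta$. Passing to graph marginals,
$$
\mathbb E_{\theta_0}\big|L_n(t)-\mathbb E_{\theta_0}[L'\mid A]\big|\le C\delta+o(1). \tag{20}
$$

Let $T_1,T_2$ be the spectral statistics of the two pairs. By Theorem 3 at $\eta=0$,
$$
Y_n(h,s)=\sqrt n\,(T_1-\mathbb E_{\theta_0}T_1)+\tau^{-1}(T_2-\mathbb E_{\theta_0}T_2)+o_P(1).
$$
So $L'$ differs by $o_P(1)$ from a function of $A$. Because $L'$ is uniformly integrable, truncation shows that $L'-\mathbb E_{\theta_0}[L'\mid A]\to0$ in $L^1$.

By Lemma 1, $Y_n(h,s)-t\cdot\Delta_n$ has $L^2$ norm $O(\delta)$, and $\sigma^2(h,s)=t^TIt+O(\delta)$. Letting $\delta\to0$ in (20) yields
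$$
L_n(t)=\exp\big(t\cdot\Delta_n-\tfrac12t^TIt\big)+o_P(1). \tag{21}
$$

### Part 7: Uniformity over the parameter space

We follow the general scheme of Ibragimov and Has'minskii (1981), beginning with a test against distant alternatives.

Apply Lemma 2 to each coordinate, to obtain vectors of spectral statistics $T_1\in\mathbb R^{d_1}$ and $T_2\in\mathbb R^{d_2}$. Put $T=(T_1,T_2)$. The derivative at $\theta_0$ of the main term in (5) is block triangular. Its diagonal blocks are close to $I_1$ and $I_2$, so it is invertible. For small $\eta_0$, large $n$ and $\eta\le\eta_0$,
$$
|\mathbb E_\theta T-\mathbb E_{\theta_0}T|\ge c\eta,\qquad
|\mathbb E_\theta T_2-\mathbb E_{\theta_0}T_2|\ge c|\beta-\beta_0|-C(\eta^2+\eta\lambda^{-1/2}). \tag{22}
$$
By (4),
$$
\|T-\mathbb E_\theta T\|_{L^p}\lesssim n^{-1/2},\qquad\|T_2-\mathbb E_\theta T_2\|_{L^p}\lesssim\tau(1+\sqrt n\,\eta). \tag{23}
$$

The graphon depends continuously on $\theta$ in cut distance. By Condition 3(a), its distance from $(S,\pi)$ is at least some $2c_0>0$ for all $\theta$ in a small neighborhood of $\Theta$ with $\eta\ge\eta_0$. Let $\mathcal A$ be the event that $A/\rho$ is within cut distance $c_0$ of $(S,\pi)$ and
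$$
\sqrt n\,|T_1-\mathbb E_{\theta_0}T_1|+\tau^{-1}|T_2-\mathbb E_{\theta_0}T_2|\le C_2 .
$$
By (F1), (F3) and (23), $\liminf\mathbb P_{\theta_0}(\mathcal A)$ is arbitrarily close to one for large $C_2$. We claim that
$$
\mathbb P_{\theta_n(t)}(\mathcal A)\lesssim|t|^{-p/3} \tag{24}
$$
for large $|t|$, as long as $\theta_n(t)$ lies in that neighborhood. Put $\xi=\sqrt n\,\eta$. There are three cases.

- If $\eta\ge\eta_0$, use (F1), (F3) and $|t|\lesssim n$.
- If $\eta<\eta_0$ and $\xi\ge|t|^{1/3}$, use the first inequalities in (22) and (23), with Markov's inequality.
- If $\eta<\eta_0$ and $\xi<|t|^{1/3}$, then $|t_1|\le\xi$, so $|t_2|\ge|t|/2$. By (22), the mean of $T_2/\tau$ moves by at least $c|t|/2-C(\xi^2+\xi)$, which is of order $|t|$. By (23), its fluctuation is $O(|t|^{1/3})$ in $L^p$.

This proves (24). We take $p=6(d+1)$.

Let $Q$ be a unit cube and let $q>d$. By Morrey's inequality, the $q$th power of the $C^{0,1-d/q}(Q)$ norm of $L_n^{1/q}$ is at most
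$$
C\int_QL_n(t)\big(1+|\nabla\log L_n(t)|^q\big)\,dt .
$$
For almost every $t$, $\nabla\log L_n(t)$ is the conditional expectation given $A$ of the normalized CGM score. By Rosenthal's and Jensen's inequalities, each of its moments under $\theta_n(t)$ is bounded. For any event $E$ determined by $A$, a change of measure and the Cauchy–Schwarz inequality now give
$$
\mathbb E_{\theta_0}\Big[1_E\,\big\|L_n^{1/q}\big\|_{C^{0,1-d/q}(Q)}^q\Big]\lesssim\int_Q\mathbb P_{\theta_n(t)}(E)^{1/2}\,dt . \tag{25}
$$

With $E$ the whole sample space, (25) gives stochastic equicontinuity. Hence (21) holds uniformly on compact sets.

With $E=\mathcal A$, sum (25) over the lattice cubes that meet $\{t:|t|>t_*,\ \theta_n(t)\in\Theta\}$, and use (24). On $\mathcal A$, both the supremum and the integral of $L_n$ over this set have expectation $O(1/t_*)$. The corresponding tails of the Gaussian curve are small in probability, because $\Delta_n$ is tight and $I>0$. Letting $n$, then $t_*$, then $C_2$ tend to infinity proves Theorem 1. ∎

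*The logistic link.* Suppose $\lambda=o(n^{2/3})$, so that $\rho=o(\lambda^{-1/2})$. The effective kernel $S_\beta/(1+\rho S_\beta)$ and its $\beta$-derivative differ from those of $S_\beta$ by $O(\rho)$. Add $\rho$ to $\zeta$ in Parts 3–5. This adds $O(\rho/\sqrt n)=o(\tau)$ to the remainder in (4), and leaves (5) unchanged. In Lemma 1 and Part 6, use the same link for the perturbed models. The Hellinger bound is preserved because $x\mapsto x/\sqrt{1+\rho x^2}$ is a contraction. The rest of the proof is identical.
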